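\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\tE}{\widetilde E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ML}{\operatorname{ML}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[The Weyl series determines the spectrum]{Inverse spectral problem for convex analytic domains: the Weyl series determines the spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the heat invariants of a convex analytic plane domain determine its entire Dirichlet spectrum: two such domains whose heat trace expansions agree from some order on are isospectral. This happens exactly when their exteriors have the same scattering phases at every energy. We deduce that the spectrum determines the capacity and the moduli of the Laurent coefficients of the exterior Riemann map. When the curvature is positive, it also determines the marked length spectrum of the billiard. No symmetry, genericity or non-degeneracy is assumed. The proof sums the Weyl series on the universal cover of the exterior and studies the sum at low energy.
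\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the information carried by the Dirichlet spectrum of a bounded convex domain $\Omega\subset\R^2$ with real analytic boundary. The main source of such information has been the wave invariants of a single periodic orbit. Building on the work of Balian and Bloch \cite{BB}, Zelditch \cite{Z1} gave an algorithm for computing them, and in \cite{Z2} he used it to recover analytic domains with a mirror symmetry. That method needs a non-degenerate orbit of simple length, so its conclusions are generic ones.

We start instead from the heat invariants. These are integrals of local expressions in the curvature, and they are usually regarded as a small part of the spectral data. We show that for \emph{every} convex analytic domain they contain all of it. Within this class they determine:
\begin{itemize}
\item every Dirichlet eigenvalue, and hence every wave invariant;
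\item the eigenvalues of the exterior scattering matrix at every energy;
\item the marked length spectrum, if the curvature is positive;
\item the moduli of the Laurent coefficients of the exterior Riemann map.
\end{itemize}
We do not recover the arguments of the Laurent coefficients. Thus Kac's question \cite{K}, whether the spectrum determines the domain itself, is not settled here for general convex analytic domains.

\subsection{Introduction to the Weyl series and inside/outside duality}

The heat invariants $a_j(\Omega)$ are the coefficients of the Weyl series
\begin{equation}\label{HEAT}
\Tr e^{\tau\Delta_\Omega}\sim\sum_{j\ge0}a_j(\Omega)\,\tau^{(j-2)/2},\qquad\tau\to0^+,
\end{equation}
where $\Delta_\Omega\le 0$ is the Dirichlet Laplacian. They characterize the disc, and they enter the compactness theorem of Osgood, Phillips and Sarnak \cite{OPS}. Berry and Howls \cite{BH} argued that their growth is governed by periodic orbits. The idea that a divergent semiclassical series can encode an exact spectrum belongs to the theory of resurgence; see Voros \cite{V}.

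Let $E=\R^2\setminus\overline\Omega$, and let $S_\Omega(k)$ be the Dirichlet scattering matrix of $E$ at energy $k^2$. It is unitary and differs from the identity by a trace class operator. Write its eigenvalues as $e^{-2i\vartheta_j(k)}$ with $0\le\vartheta_j<\pi$. The inside/outside duality proposed by Doron and Smilansky \cite{DS} was established by Eckmann and Pillet \cite[Main Theorem]{EP} in the following form.

\medskip
\noindent{\it Let $\Omega$ be bounded, smooth and simply connected. Then $k_0^2$ is a Dirichlet eigenvalue of multiplicity $M$ if and only if exactly $M$ of the phases $\vartheta_j(k)$ tend to $\pi$ as $k\uparrow k_0$.}
\medskip

\noindent So the scattering phases determine the spectrum. We will prove the converse for convex analytic domains.

Suppose that the curvature is positive. For integers $0<p<q$, let $\ML_\Omega(p,q)$ be the greatest length of a periodic billiard orbit with $q$ reflections and winding number $p$. This function is the marked length spectrum. It is equivalent to Mather's $\beta$-function, since $\beta(p/q)=-\ML_\Omega(p,q)/q$. The Poisson relation gives the unmarked lengths of a generic domain \cite{PS}. It does not label them by $(p,q)$, and orbits of equal length can cancel in the wave trace to any finite order \cite{KV}. Marvizi and Melrose \cite{MM} recovered the asymptotic expansion of $\ML_\Omega(1,q)$ as $q\to\infty$ from the spectrum, under a non-coincidence condition which Zhou \cite{Zh} has recently removed. We will recover each number $\ML_\Omega(p,q)$.

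\subsection{Summing the Weyl series}

We first need a function which is determined by the series (\ref{HEAT}). Closed rays are the obstruction, since they contribute exponentially small terms to a trace. The exterior $E$ has the same boundary heat invariants as $\Omega$ up to sign, and it has no closed reflecting rays. It does have closed rays creeping around $\partial\Omega$, and these matter in the analytic category \cite{BLR}. On the universal cover $\tE$ they no longer close up.

In \S\ref{SUM} we prove that the Weyl series determines a regularized resolvent trace $F_+(\lambda)$ of $\tE$. The tool is complex scaling up to the boundary (compare \cite{SZ}), performed in the tangential as well as the normal direction.

\subsection{The dependence on the flux}

The Laplacian of $\tE$ is a direct integral of Aharonov--Bohm operators on $E$ with flux $\alpha\in\R/\Z$. The function $F_+$ is only an average over $\alpha$, and the main step is to undo this average.

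Put $t=\lambda^2/4$. At flux $\alpha$ the energy enters through $t$ and through $\xi=t^\alpha$. In \S\ref{FLUX} we treat $\xi$ as an independent variable. For small $t$, the resulting determinant has a sequence of zeros in $\xi$, all described by one function $X(\alpha,t)$. In \S\ref{LOW} we read off the Taylor series of $X$ at $(0,0)$ from the terms $t^j|\log t|^{-k}$ in the low energy behaviour of the average. This yields, in \S\ref{SCAT}, the traces of all powers of the scattering matrix at every flux and energy.

The $q$th power involves $q$ reflections, and its $p$th Fourier coefficient in $\alpha$ selects the winding number $p$. At imaginary frequency the dominant contributions have one sign, so they cannot cancel (\S\ref{TF}).

The closest precedent known to us is the theorem of Eskin, Ralston and Trubowitz \cite{ERT} that, for analytic potentials and generic lattices, the periodic spectrum determines all the Floquet spectra. Their argument starts from the full spectrum and separates deck transformations by their lengths.

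\subsection{Main results}

\begin{theo}\label{MAIN}
Let $\Omega_1,\Omega_2\subset\R^2$ be bounded convex domains with real analytic boundary. The following are equivalent:
\begin{enumerate}
\item[(i)] $a_j(\Omega_1)=a_j(\Omega_2)$ for all but finitely many $j$;
\item[(ii)] $\Omega_1$ and $\Omega_2$ have the same Dirichlet eigenvalues, with multiplicities;
\item[(iii)] for every $k>0$, the operators $S_{\Omega_1}(k)$ and $S_{\Omega_2}(k)$ have the same eigenvalues different from $1$, with multiplicities.
\end{enumerate}
\end{theo}

\begin{theo}\label{MLS}
If these conditions hold and both boundaries have positive curvature, then $\ML_{\Omega_1}(p,q)=\ML_{\Omega_2}(p,q)$ for all $0<p<q$.
\end{theo}

Write the conformal map from $\{|w|>1\}$ onto $E$ as
\begin{equation}\label{RIEM}
z=\rho w+b_0+\sum_{n\ge1}b_nw^{-n}.
\end{equation}
Here $\rho>0$ is the logarithmic capacity, and $b_0$ only records the position of $\Omega$.

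\begin{theo}\label{COEF}
If the conditions of Theorem \ref{MAIN} hold, then $\Omega_1$ and $\Omega_2$ have the same $\rho$ and the same $|b_n|$ for every $n\ge1$.
\end{theo}

\begin{cor}\label{COR}
\noindent{\rm(a)} Let $\Omega_1,\Omega_2$ be isospectral smooth convex domains of positive curvature, one of which is analytic. Then the conclusions of all three theorems hold.

\noindent{\rm(b)} Every ellipse is determined up to congruence by its heat invariants among convex analytic domains.

\noindent{\rm(c)} A Hausdorff continuous path of convex analytic domains, all symmetric about the $x$-axis and with the same heat invariants, consists of translates of one domain.
\end{cor}

Parts (b) and (c) may be compared with \cite{HZ} and \cite{DKW}. Those papers allow non-analytic competitors, but they concern nearly circular domains and use the full Laplace or length spectrum.

Analyticity cannot be dropped in passing from heat invariants to lengths, as a cut-and-paste construction like that of \cite{BK} shows. Let $\chi\ge0$ be a small bump function with short support on the circle. The domains with support functions $1+\chi(\beta)+\chi(\beta-\beta_0)$, for $\beta_0=\pi/2$ and $\beta_0=\pi$, have equal heat invariants and different diameters.

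\tableofcontents

\section{Billiards and the action functional}\label{BILL}

We begin with the geometry. Let $s$ be counterclockwise arclength on $\partial\Omega$, $L$ the perimeter, $\kappa(s)\ge0$ the curvature, and $n$ the distance to $\Omega$. By convexity,
\begin{equation}\label{METRIC}
\tE=\{(s,n):s\in\R,\ n>0\},\quad\text{with metric } dn^2+J^2ds^2,\quad J=1+n\kappa(s).
\end{equation}

In the rest of this section, which is used only in \S\ref{TF}, we assume $\kappa>0$ and $0\in\Omega$. Put $\omega(\beta)=(\cos\beta,\sin\beta)$, and let $h>0$ be the support function. The boundary point with outward normal $\omega(\beta)$ is
\[
z(\beta)=h(\beta)\omega(\beta)+h'(\beta)\omega(\beta+\pi/2),\qquad\text{and } ds=(h+h'')\,d\beta .
\]
Define
\[
H(\vartheta,\vartheta')=\begin{cases}
-\int_{\vartheta'}^{\vartheta}h,&\vartheta'-\vartheta\le0,\\[2pt]
2h\big(\frac{\vartheta+\vartheta'}2\big)\sin\frac{\vartheta'-\vartheta}2,&0\le\vartheta'-\vartheta\le2\pi,\\[2pt]
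-\int_{\vartheta+\pi}^{\vartheta'-\pi}h,&\vartheta'-\vartheta\ge2\pi .
\end{cases}
\]
The middle line is the generating function of Bialy and Mironov \cite{BM}. The other two will describe creeping rays.

A \emph{configuration} of type $(p,q)$ is a real sequence $\vartheta_0,\dots,\vartheta_q$ with $\vartheta_q=\vartheta_0+2\pi p$. Its \emph{action} is $\sum_kH(\vartheta_{k-1},\vartheta_k)$. We call it \emph{reflecting} if all steps $\vartheta_k-\vartheta_{k-1}$ lie in $(0,2\pi)$.

\begin{prop}\label{ACTION}
Let $0<p<q$. The maximal action of a configuration of type $(p,q)$ is $\ML_\Omega(p,q)$. The supremum $\mathcal L'$ over non-reflecting configurations satisfies $0\le\mathcal L'<\ML_\Omega(p,q)$.
\end{prop}

\begin{proof}
Since $h>0$, we have
\begin{equation}\label{COERC}
H(\vartheta,\vartheta')\le C-c|\vartheta'-\vartheta|.
\end{equation}
So both suprema are attained. Configurations with steps in $\{0,2\pi\}$ show that $\mathcal L'\ge0$.

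The function $H$ is $C^1$. In the three regions, the pair $(-\partial_1H,\partial_2H)$ equals respectively
\[
(h(\vartheta),h(\vartheta')),\qquad(z\cdot\omega(\vartheta),\,z\cdot\omega(\vartheta')),\qquad(-h(\vartheta+\pi),-h(\vartheta'+\pi)),
\]
where $z=z(\frac{\vartheta+\vartheta'}2)$. For steps in $(0,2\pi)$, the middle values lie strictly between the outer ones. At a critical configuration $\partial_2H(\vartheta_{k-1},\vartheta_k)=-\partial_1H(\vartheta_k,\vartheta_{k+1})$. Hence the steps are all $\le0$, all $\ge2\pi$, or all in $(0,2\pi)$. Only the last case is compatible with $0<p<q$. In particular every maximizer is reflecting.

For a reflecting configuration put $z_k=z(\frac{\vartheta_{k-1}+\vartheta_k}2)$ and $v_k=\omega(\vartheta_k+\pi/2)$. The critical point equations say that $z_{k+1}-z_k$ is a positive multiple of $v_k$. Since $v_{k-1}-v_k$ is normal to $\partial\Omega$ at $z_k$, the critical configurations are exactly the periodic orbits of type $(p,q)$. Their action is
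\[
\sum z_k\cdot(v_{k-1}-v_k)=\sum v_k\cdot(z_{k+1}-z_k),
\]
which is their length.
\end{proof}

\section{Heat trace and resolvent trace asymptotics}\label{SUM}

The purpose of this section is to show that the Weyl series determines a resolvent trace on $\tE$. The domain is convex and analytic, and its curvature may have zeros.

We use the two constants theorem in the following form. Suppose $f$ is holomorphic in a disc centred at $0$, with $|f|\le M$ in the disc and $|f|\le m\le M$ on the real diameter. Then $|f|\le m^{1/3}M^{2/3}$ in the disc of half the radius.

\subsection{Regularized traces}

Let $V$ be an open subset of $\R^2$ or of $\tE$. Denote by $\GG_V(\lambda,x)$ the diagonal of the kernel of $(\lambda^2-\Delta_V)^{-2}$, with Dirichlet conditions and $\Re\lambda>0$. In the plane it equals $1/4\pi\lambda^2$.

\begin{lem}\label{LOCAL}
For $\Re\lambda\ge1$ we have $|\GG_V(\lambda,x)|\le C|\lambda|^4$. If the intrinsic balls of radius $d\ge1$ about $x\in V$ and $x'\in V'$ are isometric, with $x$ corresponding to $x'$, then
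\[
|\GG_V(\lambda,x)-\GG_{V'}(\lambda,x')|\le C|\lambda|^4e^{-d\Re\lambda/4}.
\]
The constant $C$ is absolute.
\end{lem}

\begin{proof}
The heat kernel of $V$ is at most $1/4\pi\tau$ on the diagonal. This follows from domain monotonicity, together with the fact that the heat kernel of $E$ is the sum of that of $\tE$ over deck transformations. So the spectral measure of $\sqrt{-\Delta_V}$ at $x$ gives mass at most $\xi^2$ to $[0,\xi]$. Since $|\lambda^2+\xi^2|\ge c(1+\xi^2)/|\lambda|^2$, the first bound follows.

For the second, write
\[
(\lambda^2+\xi^2)^{-2}=\frac1{2\lambda^3}\int_0^\infty(1+\lambda\tau)e^{-\lambda\tau}\cos\tau\xi\,d\tau .
\]
Split the integral with a cutoff $\chi(\tau/d)$, where $\chi=1$ on $[0,1/2]$ and $\chi$ is supported in $[0,1)$. By finite propagation speed the first piece contributes equally at $x$ and $x'$. Integration by parts bounds the second piece by $C|\lambda|^4e^{-d\Re\lambda/4}(1+\xi)^{-4}$.
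\end{proof}

We define
\[
F_+(\lambda)=\int_0^L\!\!\int_0^\infty\Big(\GG_{\tE}-\frac1{4\pi\lambda^2}\Big)J\,dn\,ds,\qquad
F_-(\lambda)=\int_\Omega\Big(\GG_\Omega-\frac1{4\pi\lambda^2}\Big)dx .
\]
By Lemma \ref{LOCAL} and its rescalings, $F_+$ is holomorphic for $\Re\lambda>0$ and is $O(|\lambda|^4)$ for $\Re\lambda\ge1$. The Laplace transform of (\ref{HEAT}) gives
\begin{equation}\label{WEYL}
F_-(\lambda)\sim\sum_{j\ge1}\Gamma(j/2+1)\,a_j\,\lambda^{-j-2},\qquad\lambda\to+\infty .
\end{equation}

\subsection{Truncated traces with complex parameters}

For $a,b>0$ let $V(s_0)=\{|s-s_0|<a,\ 0<n<b\}\subset\tE$, and put
\[
F(\lambda;a,b)=\int_0^L\!\!\int_0^{b/2}\Big(\GG_{V(s_0)}(\lambda,(s_0,n))-\frac1{4\pi\lambda^2}\Big)J(s_0,n)\,dn\,ds_0 .
\]
For $a,b\ge2$ and $\Re\lambda\ge1$, Lemma \ref{LOCAL} gives
\begin{equation}\label{TRUNC}
|F_+(\lambda)-F(\lambda;a,b)|\le Cb^2|\lambda|^4e^{-\min(a,b)\Re\lambda/8}.
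\end{equation}

Substitute $s=s_0+ay_1$ and $n=by_2$, with $y\in(-1,1)\times(0,1)$. Then $J=1+by_2\kappa(s_0+ay_1)$. The resolvent becomes $P^{-1}J$, where $P$ is the Dirichlet realization of
\begin{equation}\label{P}
P=-a^{-2}\partial_{y_1}J^{-1}\partial_{y_1}-b^{-2}\partial_{y_2}J\partial_{y_2}+\lambda^2J .
\end{equation}
The kernel of $P^{-1}$ is symmetric. Hence, with $y=(0,y_2)$,
\begin{equation}\label{FAB}
F(\lambda;a,b)=\int_0^L\!\!\int_0^{1/2}\Big(\frac1a\int P^{-1}(y,y')^2J(y')\,dy'-\frac b{4\pi\lambda^2}\Big)J(y)\,dy_2\,ds_0 .
\end{equation}

Call a triple $(\lambda,a,b)$ of non-zero complex numbers \emph{admissible} if:
\begin{itemize}
\item $\kappa$ is holomorphic near the strip $|\Im s|\le|\Im a|$, and $J$ does not vanish;
\item all values of $a^{-2}J^{-1}$, $b^{-2}J$ and $\lambda^2J$, for $s_0\in\R$ and $y$ in the closed rectangle, lie in one half-plane $\{z:\Re e^{i\phi}z>0\}$.
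\end{itemize}
These conditions are open. When they hold, $P:H^1_0\to H^{-1}$ is invertible by the Lax--Milgram lemma. The segment $\{y_1=0,\ 0\le y_2\le\frac12\}$ avoids the corners, so elliptic regularity bounds $P^{-1}$ from $L^2$ into $H^2$ near it. By Sobolev embedding, $P^{-1}(y,\cdot)$ is bounded in $L^2$ for $y$ on the segment. Thus (\ref{FAB}) defines a holomorphic function on the set of admissible triples. The same estimates give
\begin{equation}\label{POLY}
F(\lambda;a,b)=O(|\lambda|^4),\qquad|\lambda|\ge1,
\end{equation}
when $(\lambda/|\lambda|,a,b)$ stays in a compact set of admissible triples.

\subsection{Exponential accuracy of the Weyl series}

\begin{prop}\label{GEVREY}
Put $\gamma_j=(-1)^j\Gamma(\frac{j+3}2)a_{j+1}$. There are $C,c>0$ such that for all $m\ge1$ and $\lambda\ge C$,
\[
\Big|\lambda^3F_+(\lambda)-\sum_{j<m}\gamma_j\lambda^{-j}\Big|\le C^{m+1}m!\,\lambda^{-m}+Ce^{-c\lambda}.
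\]
\end{prop}

\begin{proof}
For integers $N\ge2$ put $g_N(\epsilon)=\epsilon^{-3}F(1/\epsilon;N\epsilon,N\epsilon)$. Here
\[
(N\epsilon)^2P=-\partial_{y_1}J^{-1}\partial_{y_1}-\partial_{y_2}J\partial_{y_2}+N^2J,
\]
and the powers of $\epsilon$ in (\ref{FAB}) cancel. So for some small $r>0$ independent of $N$, the function $g_N$ is holomorphic in $|\epsilon|<4r/N$ and bounded there by $CN^7$.

For real $\epsilon\neq 0$ let $g(\epsilon)=|\epsilon|^{-3}F_{\pm}(1/|\epsilon|)$, where $\pm$ is the sign of $\epsilon$. Negative $\epsilon$ in $g_N$ produces the metric $dn^2+(1-n\kappa)^2ds^2$ of the interior collar. Dilate the domain by $1/|\epsilon|$. The spectral parameter becomes $1$, the rectangles have size $N$, and the perimeter becomes $L/|\epsilon|$. The traces acquire a factor $\epsilon^4$. Lemma \ref{LOCAL} therefore gives
\begin{equation}\label{GN}
|g(\epsilon)-g_N(\epsilon)|\le Ce^{-cN},\qquad\epsilon\text{ real},\quad0<|\epsilon|<4r/N .
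\end{equation}

Put $d_1=g_2$ and $d_N=g_{N+1}-g_N$ for $N\ge2$. By (\ref{GN}) and the two constants theorem, $|d_N|\le Ce^{-cN}$ on $|\epsilon|\le r/N$, with a smaller $c$. The Taylor coefficients of $d_N$ thus satisfy $|d_{N,j}|\le Ce^{-cN}(N/r)^j$. Set $\gamma_j'=\sum_Nd_{N,j}$ and $K=\lfloor r/(2|\epsilon|)\rfloor$. Then
\[
g(\epsilon)-\sum_{j<m}\gamma'_j\epsilon^j=(g-g_K)(\epsilon)+\sum_{N<K}\sum_{j\ge m}d_{N,j}\epsilon^j-\sum_{N\ge K}\sum_{j<m}d_{N,j}\epsilon^j .
\]
We have $N|\epsilon|/r\le\frac12$ in the first double sum and $N|\epsilon|/r\ge\frac14$ in the second. So the right side is at most
\[
Ce^{-cK}+Cm\Big(\frac{4|\epsilon|}r\Big)^m\sum_NN^me^{-cN}\le Ce^{-c'/|\epsilon|}+C_1^{m+1}m!\,|\epsilon|^m .
\]
Letting $\epsilon\to0^-$ and comparing with (\ref{WEYL}) shows that $\gamma'_j=\gamma_j$.
\end{proof}

\subsection{Continuation past the imaginary axis}

The next proposition is where convexity and the passage to $\tE$ are used.

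\begin{prop}\label{ROT}
Let $A_0>0$. For all sufficiently small $\delta>0$ there is a holomorphic function $F^\sharp(\lambda)=O(|\lambda|^4)$ on
\[
\{|\lambda|\ge2,\ -\pi/4\le\arg\lambda\le\pi/2+\delta\}
\]
such that $F_+-F^\sharp=O(e^{-A_0|\lambda|})$ for $|\arg\lambda|\le\pi/4$.
\end{prop}

\begin{proof}
Fix $R\ge4+100A_0$, and take $a=Re^\eta$, $b=Re^{K\eta}$. The logarithmic derivative of $J$ at $\eta=0$ is
\[
\ell=Ry_2\,(K\kappa+Ry_1\kappa')/J .
\]
Since $\kappa\ge0$, we have $|\kappa'|\le C\sqrt\kappa$. It follows that
\[
-C^2R^3/4K\le\ell\le K+R^2\max|\kappa'| .
\]
Fix $K$ so large that $-\frac12\le\ell\le2K-2$.

Put $F^\sharp(\lambda)=F(\lambda;a,b)$ with $\eta=-8i\delta$. Up to $O(\delta^2)$, the arguments of the three coefficients in (\ref{P}) are
\[
8\delta(2+\ell)\ge12\delta,\qquad8\delta(2K-\ell)\ge16\delta,\qquad2\arg\lambda-8\delta\ell\le\pi+6\delta .
\]
For $\pi/4\le\arg\lambda\le\pi/2+\delta$ they all lie in $(8\delta,\pi+8\delta)$. For $|\arg\lambda|\le\pi/4$ they lie within $\pi/4+O(\delta)$ of $\arg\lambda$. So the triples are admissible, and (\ref{POLY}) applies.

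When $|\arg\lambda|\le\pi/4$, the triples are in fact admissible for all $\eta$ in a small disc $|\eta|\le\eta_0$. On this disc $F(\lambda;a,b)-F_+(\lambda)$ is holomorphic in $\eta$ and is $O(|\lambda|^4)$. On the real diameter it is $O(|\lambda|^4e^{-R|\lambda|/32})$, by (\ref{TRUNC}). If $8\delta\le\eta_0/2$, the two constants theorem gives the stated estimate.
\end{proof}

\begin{theo}\label{QA}
Under condition {\rm(i)} of Theorem \ref{MAIN}, the difference $F_+^{\Omega_1}-F_+^{\Omega_2}$ is a polynomial in $1/\lambda$.
\end{theo}

\begin{proof}
Let $f$ be this difference minus its asymptotic series, which is a finite sum. Proposition \ref{GEVREY}, with $m$ a small multiple of $\lambda$, shows that $f$ decays exponentially on the positive axis. Let $A\in(0,\infty]$ be the supremum of its decay rates. For $0<A'<A$, the Phragm\'en--Lindel\"of principle in two quadrants gives
\[
|f(\lambda)|\le C|\lambda|^4e^{-A'\Re\lambda},\qquad\Re\lambda\ge1 .
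\]

Suppose that $A<\infty$. Apply Proposition \ref{ROT} to both domains with $A_0>A$, and let $f^\sharp$ be the resulting approximation to $f$. Define $B$ by $B\cos(\pi/4+\delta)=A'\cos(\pi/4)$. The function
\[
\lambda^{-4}f^\sharp(\lambda)\exp(Be^{-i\delta}\lambda)
\]
is of exponential type and is bounded on the boundary of a truncated sector of opening less than $\pi$. Hence it is bounded. So $f$ decays on the positive axis at every rate less than
\[
\min(A_0,B\cos\delta)=\min\Big(A_0,\frac{A'}{1-\tan\delta}\Big).
\]
Since $\delta$ does not depend on $A'$, this exceeds $A$ when $A'$ is close to $A$. That is a contradiction.

Thus $A=\infty$. A polynomially bounded holomorphic function in a half-plane with this property is zero.
\end{proof}

\section{The flux determinant}\label{FLUX}

In \S\S\ref{FLUX}--\ref{SCAT} we translate each domain so that $b_0=0$ in (\ref{RIEM}). Since $b_0$ is an average over the whole boundary, this puts $0$ in $\Omega_i$. After a common dilation, both closures lie in the open unit disc, so $\rho_i<1$. We write $t=\lambda^2/4$ and use polar coordinates $(r,\varphi)$, with $\varphi\in\R$ on $\tE$.

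\subsection{Definition of the determinant}

A function has \emph{flux} $\alpha$ if $u(r,\varphi+2\pi)=e^{2\pi i\alpha}u(r,\varphi)$. We expand such functions in the basis $e^{i\mu\varphi}$, where
\[
\mu=\alpha+m,\qquad m\in\Z .
\]
On the unit circle this identifies $L^2$ and $H^1$ with sequence spaces $\ell^2$ and $\ell^2_1$.

Let $\mathcal A=E\cap\{r<1\}$. Given $f$ of flux $\alpha$ on the unit circle, solve $\Delta u=4tu$ in $\mathcal A$, with $u=f$ at $r=1$ and $u=0$ on $\partial\Omega$. Set $\Lambda(\alpha,t)f=\partial_ru|_{r=1}$. This is defined for real $\alpha$ and $t\ge0$. By the diamagnetic and Poincar\'e inequalities and the Lax--Milgram lemma, it is also defined and holomorphic for small complex $t$ and for $\alpha$ in a strip $\Sigma=\{|\Im\alpha|<\alpha_0\}$. We take $\alpha_0<\pi/|\log\rho_i|$, so that $\rho_i^{2\alpha}\ne1$ for $\alpha\in\Sigma\setminus\{0\}$. The set $\Sigma'=\Sigma\setminus\Z$ is connected.

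The solutions for two different obstacles differ by a solution vanishing on the unit circle. So $\Lambda_1-\Lambda_2$ is smoothing. Comparison with a concentric disc shows that $\Lambda-\diag(|m|)$ is bounded on $\ell^2$.

Next we specify the behaviour of solutions in $r>1$. Put
\[
U_\mu(r)=r^\mu\sum_{k\ge0}\frac{(tr^2)^k}{k!\,(1+\mu)_k}=\Gamma(1+\mu)\,t^{-\mu/2}I_\mu(\lambda r),\qquad\varpi(\mu)=\frac{\Gamma(1-\mu)}{\Gamma(1+\mu)} .
\]
For $\alpha\in\Sigma'$ and a new variable $\xi\ne0$, define
\begin{equation}\label{EM}
e_m=U_{-\mu}-\xi t^m\varpi(\mu)U_\mu,\qquad\Theta_m=e_m'(1)/e_m(1),\qquad\Theta=\diag(\Theta_m).
\end{equation}
Note that $\Theta_m$ is unchanged if $e_m$ is multiplied by a constant. At the \emph{physical} value $\xi=t^\alpha$, the function $e_m$ is a multiple of the decaying solution $K_\mu(\lambda r)$.

As $m\to+\infty$, the series gives $U_{-\mu}(1)=1+O(1/m)$ and $U'_{-\mu}(1)=-m+O(1)$, while $\varpi(\mu)$ decays faster than exponentially. The same holds with $\mu$ replaced by $-\mu$ as $m\to-\infty$. Hence
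\begin{equation}\label{THETA}
\Theta_m=-|m|+O(1)\qquad\text{for large }|m|,
\end{equation}
locally uniformly in the parameters. So $\Lambda-\Theta:\ell^2_1\to\ell^2$ is Fredholm of index zero whenever all $\Theta_m$ are finite. The \emph{flux determinant} is
\[
Q(\alpha,\xi,t)=\det\big[(\Lambda_1-\Theta)(\Lambda_2-\Theta)^{-1}\big].
\]
Relabelling the modes shows that
\begin{equation}\label{PER}
Q(\alpha+1,\xi t,t)=Q(\alpha,\xi,t).
\end{equation}

Let $\flat$ denote compression to the modes $m\ne0$. When $\Lambda^\flat-\Theta^\flat$ is invertible, form the Schur complement
\[
W=\Lambda_{00}-\Lambda_{0\flat}(\Lambda^\flat-\Theta^\flat)^{-1}\Lambda_{\flat0}.
\]
If this is possible for both domains, then
\begin{equation}\label{SCHUR}
Q=Q^\flat\,\frac{W_1-\Theta_0}{W_2-\Theta_0},\qquad Q^\flat=\det\big[(\Lambda_1^\flat-\Theta^\flat)(\Lambda_2^\flat-\Theta^\flat)^{-1}\big]\ne0 .
\end{equation}

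\begin{lem}\label{HARM}
Let $\alpha\in\Sigma'\cup\{0\}$ and $t=0$, and set $\Theta_m=-\sgn(m)\mu$ for $m\ne0$. Then $\Lambda^\flat-\Theta^\flat$ is invertible and
\[
W=\alpha\,\frac{1+\rho^{2\alpha}}{1-\rho^{2\alpha}}\qquad\big(W=1/|\log\rho|\text{ if }\alpha=0\big).
\]
\end{lem}

\begin{proof}
Let $\alpha\ne0$, and suppose that $(\Lambda f)_m=\Theta_mf_m$ for all $m\neq0$. Continue the solution $u$ from $\mathcal A$ to $r>1$, mode by mode. The result is harmonic in $E$ and vanishes on $\partial\Omega$. Near infinity it has the form
\begin{equation}\label{FORM}
\sum_{m\le0}A_mz^{\alpha+m}+\sum_{m\ge0}B_m\bar z^{-\alpha-m}.
\end{equation}
It has the same form in the conformal coordinate $w$ of (\ref{RIEM}). Each Fourier mode $m\ne0$ in $\arg w$ is therefore a single power of $|w|$. It vanishes at $|w|=1$, so it is zero. Thus $u$ is a multiple of $w^\alpha-\bar w^{-\alpha}$. Conversely, this function has the required properties.

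Its zeroth mode in $r\ge1$ is $(r/\rho)^\alpha-(r/\rho)^{-\alpha}$, which does not vanish at $r=1$. Hence $\Lambda^\flat-\Theta^\flat$ is injective, and so invertible. Moreover $W$ is the logarithmic derivative of this mode at $r=1$. The case $\alpha=0$ is the same, with the solution $\log|w|$.
\end{proof}

\subsection{The limit $t\to0$}

To follow all scales $\xi\approx t^{-k}$ at once, put $\xi_k=\xi t^k$ and $\eta_k=t/\xi_k$. Glue copies of $\C^2$, with coordinates $(\xi_k,\eta_k)$ for $k\in\Z$, by
\[
\xi_{k+1}=\xi_k^2\eta_k,\qquad\eta_{k+1}=1/\xi_k .
\]
On the resulting complex surface $t=\xi_k\eta_k$ is holomorphic. It vanishes to first order on a chain of Riemann spheres
\[
C_k=\{\eta_k=0\}\cup\{\xi_{k+1}=0\}.
\]
The coordinate on $C_k$ is $\xi_k$. The spheres $C_{k-1}$ and $C_k$ cross at the origin of the $k$th chart, which we call a node.

In that chart, $e_m$ is proportional to
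\[
U_{-\mu}-\xi_kt^{m-k}\varpi(\mu)U_\mu\quad(m\ge k),\qquad U_\mu-\eta_kt^{k-1-m}\varpi(-\mu)U_{-\mu}\quad(m<k).
\]
So $\Theta^\flat$ is holomorphic near the whole sphere $C_0$ and satisfies (\ref{THETA}) there. On $C_0$ it has the value in Lemma \ref{HARM}. Consequently $Q^\flat$, $1/Q^\flat$ and the $W_i$ are holomorphic near $C_0$, jointly with $\alpha\in\Sigma'$.

\begin{prop}\label{X}
To each domain is associated a series $X(\alpha,t)=\sum_jX_j(\alpha)t^j$, holomorphic near $\Sigma'\times\{0\}$, such that
\begin{equation}\label{XPROP}
X_0(\alpha)=\varpi(\alpha)\rho^{2\alpha},\qquad X(-\alpha,t)X(\alpha,t)=1 .
\end{equation}
Near $C_k$ we have
\begin{equation}\label{FACT}
Q=\mathcal U_k\,\frac{1-\xi_kX^{(1)}(\alpha+k,t)}{1-\xi_kX^{(2)}(\alpha+k,t)},
\end{equation}
where $\mathcal U_k$ is holomorphic and has no zeros.
\end{prop}

\begin{proof}
Consider $We_0(1)-e_0'(1)$. By Lemma \ref{HARM}, on $C_0$ it equals
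\[
W(1-\xi\varpi(\alpha))+\alpha(1+\xi\varpi(\alpha))=\frac{2\alpha}{1-\rho^{2\alpha}}\,\big(1-\xi\varpi(\alpha)\rho^{2\alpha}\big).
\]
By the implicit function theorem, its zeros near $C_0$ form one graph $\xi=1/X(\alpha,t)$. Its quotient by $1-\xi X$ is holomorphic and without zeros near $C_0$, including the point $\xi=\infty$. Now (\ref{SCHUR}) gives (\ref{FACT}) for $k=0$, and (\ref{PER}) gives it for all $k$.

By Green's formula, the transpose of $\Lambda(\alpha,t)$ is $\Lambda(-\alpha,t)$, after the relabelling $m\to-m$. Also $\Theta_{-m}(-\alpha,1/\xi,t)=\Theta_m(\alpha,\xi,t)$. So $\Lambda-\Theta$ is singular at $(\alpha,\xi)$ exactly when it is singular at $(-\alpha,1/\xi)$. This proves (\ref{XPROP}).
\end{proof}

The zeros control $Q$ up to a factor independent of $\xi$, in the following sense.

\begin{lem}\label{CHAIN}
Let $j\ge1$, and suppose that $X^{(1)}_n=X^{(2)}_n$ on $\Sigma'$ for all $n<j$. Put $d=(X_j^{(1)}-X_j^{(2)})/X_0$. Then near $C_0\setminus\{\xi=1/X_0\}$,
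\[
\log Q=\sum_{n<j}c_n(\alpha)t^n+t^j\Phi ,
\]
where $\Phi$ is holomorphic and
\[
\Phi|_{C_0}=c_j(\alpha)-d(\alpha)\frac{\xi X_0(\alpha)}{1-\xi X_0(\alpha)} .
\]
The coefficients $c_0,\dots,c_j$ do not depend on $\xi$.
\end{lem}

\begin{proof}
Fix $\alpha$. By (\ref{FACT}), $\mathcal U_{k-1}\equiv\mathcal U_k$ modulo $t^j$ near their common node. Suppose that for some $n<j$ we have $\mathcal U_k=P(t)+t^nV_k$ for all $k$, with $V_k$ holomorphic and $P$ a polynomial independent of $k$. This is trivially true for $n=0$.

Each $V_k$ is constant on the compact curve $C_k$. Also $V_{k-1}\equiv V_k$ modulo $t$ near the node. Hence all the $V_k$ equal one constant $v$ on $\{t=0\}$, and $V_k-v$ is divisible by $t$. This is the same statement with $n+1$ in place of $n$.

Thus $\mathcal U_0=P(t)+t^jV$, where $V$ is again constant on $C_0$. Take the logarithm of (\ref{FACT}).
\end{proof}

\subsection{Small flux}

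The expansion just obtained is not uniform as $\alpha\to0$. There we use the variables
\begin{equation}\label{VARS}
\tau_\pm=t\,\frac{\xi^{\pm1}-1}\alpha,\qquad\zeta=-\alpha\,\frac{1+\xi\varpi(\alpha)}{1-\xi\varpi(\alpha)} .
\end{equation}

\begin{lem}\label{ZERO}
\noindent{\rm(a)} There is a function $\Psi$, holomorphic near the origin of $\C^5$, such that $\log Q=\Psi(\alpha,\zeta,t,\tau_+,\tau_-)$. It satisfies $\partial_\zeta\Psi(0)=\log(\rho_1/\rho_2)$.

\noindent{\rm(b)} $X(\alpha,t)$ is holomorphic near $(0,0)$, and $X(0,t)=1$.
\end{lem}

\begin{proof}
For $m\ge1$ write
\[
e_m=\big(U_{-\mu}-t^m\varpi(\mu)U_\mu\big)-\tau_+t^{m-1}\,\alpha\varpi(\mu)\,U_\mu .
\]
Both terms are regular at $\alpha=0$, the first because $I_{-m}=I_m$. The estimates leading to (\ref{THETA}) hold on a small circle about $\alpha=0$, and so they hold inside it by the maximum principle. The modes $m\le-1$ are treated in the same way with $\tau_-$. By Lemma \ref{HARM}, the functions $Q^\flat$ and $W_i$ are holomorphic in $(\alpha,t,\tau_+,\tau_-)$ and non-zero near the origin.

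Put $U^+=(U_\alpha+U_{-\alpha})/2$ and $U^-=(U_\alpha-U_{-\alpha})/2\alpha$. These are regular at $\alpha=0$, and $e_0$ is proportional to $U^++\zeta U^-$. So $\Theta_0$ is holomorphic in $(\alpha,\zeta,t)$ for bounded $\zeta$ and small $t$, and $\Theta_0=\zeta$ at $t=0$. Part (a) now follows from (\ref{SCHUR}).

For (b), put $\xi=1+\alpha l$. Then $\tau_+=tl$ and $\tau_-=-tl/(1+\alpha l)$. The function $\zeta$ is meromorphic in $(\alpha,l)$, and it equals $2/(l+\varpi'(0))$ at $\alpha=0$. So at $\alpha=t=0$ the equation $W=\Theta_0$ has a simple root in $l$. It continues to a holomorphic root $l(\alpha,t)$, and $1/X=1+\alpha\,l(\alpha,t)$.
\end{proof}

\section{Low energy expansion of the trace}\label{LOW}

In this section we show that the Weyl series determines $X$. For real $\alpha$ and $t>0$, let $\Theta^{\rm ph}$ be the value of $\Theta$ at $\xi=t^\alpha$. The operators $B_i=\Lambda_i-\Theta^{\rm ph}$ are positive and invertible. So $Q(\alpha,t^\alpha,t)$ is a positive function, continuous and $1$-periodic in $\alpha$. Define
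\[
\mathcal I(t)=\int_0^1\log Q(\alpha,t^\alpha,t)\,d\alpha .
\]

\begin{lem}\label{BK}
Assume condition {\rm(i)} of Theorem \ref{MAIN}. Then for small $t>0$, $\mathcal I(t)$ is the sum of a function holomorphic at $0$ and a finite linear combination of $\log t$, $t\log t$ and integer powers of $t^{1/2}$.
\end{lem}

\begin{proof}
Fix one domain. Let $R_\alpha=(\lambda^2-\Delta)^{-1}$ on functions of flux $\alpha$ in $E$. Let $R^{\mathcal A}_\alpha\oplus R^{\rm out}_\alpha$ be the same resolvent with an additional Dirichlet condition on the unit circle. Let $\mathcal P$ be the Poisson operator from that circle to both of its sides. Green's formula gives the standard Krein identities
\[
R_\alpha-R^{\mathcal A}_\alpha\oplus R^{\rm out}_\alpha=\mathcal PB^{-1}\mathcal P^*,\qquad\partial B/\partial(\lambda^2)=\mathcal P^*\mathcal P .
\]
Both $B^{-1}$ and $\mathcal P^*\mathcal P$ have order $-1$ on the circle. So the resolvent difference is of trace class, with trace $\Tr B^{-1}\partial B/\partial(\lambda^2)$. Differentiate once more and subtract the results for the two domains. This shows that $-\frac1{16}\frac{d^2}{dt^2}\log Q(\alpha,t^\alpha,t)$ is the difference, between $\Omega_1$ and $\Omega_2$, of
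\begin{equation}\label{KREIN}
\int_{\mathcal A}R_\alpha^2(x,x)\,dx+\int_{r>1}\big(R_\alpha^2-(R_\alpha^{\rm out})^2\big)(x,x)\,dx-\Tr(R^{\mathcal A}_\alpha)^2 .
\end{equation}

The kernel of $R_\alpha^2$ is the sum over deck transformations of the kernel on $\tE$, with weights $e^{2\pi ik\alpha}$. Hence $\int_0^1R_\alpha^2(x,x)\,d\alpha=\GG_{\tE}(\lambda,x)$. By domain monotonicity on the cover, the second integrand in (\ref{KREIN}) is dominated by its value at $\alpha=0$. So we may integrate in $\alpha$, and the first two terms give
\[
F_+^\Omega(\lambda)-F_+^{\rm disc}(\lambda)+|\mathcal A|/4\pi\lambda^2 .
\]
The last term of (\ref{KREIN}) is holomorphic near $t=0$, uniformly in $\alpha$, by the diamagnetic inequality. Now apply Theorem \ref{QA} and integrate twice in $t$.
\end{proof}

\begin{prop}\label{CRUCIAL}
Assume condition {\rm(i)} of Theorem \ref{MAIN}. Then $X^{(1)}=X^{(2)}$.
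\end{prop}

\begin{proof}
Suppose not, and let $j\ge0$ be the least index with $X^{(1)}_j\not\equiv X_j^{(2)}$. Put $x=-\log t$. We will find a polynomial $P$ and an integer $k\ge1$ such that
\begin{equation}\label{GOAL}
|\mathcal I(t)-P(t)|\asymp t^jx^{-k-1},\qquad t\to0^+ .
\end{equation}
This contradicts Lemma \ref{BK}, according to which $\mathcal I-P$ is either zero or asymptotic to a multiple of $t^{n/2}$ or $t^{n/2}x$ for some integer $n$.

Fix a small $\delta<1/(j+2)$, and integrate over the period $[-\delta,1-\delta]$.

For $\delta\le\alpha\le1-\delta$, the physical point $(\xi_0,\eta_0)=(t^\alpha,t^{1-\alpha})$ is within $O(t^\delta)$ of a node. This interval therefore contributes a polynomial in $t$ plus $O(t^{j+\delta})$. This follows from (\ref{FACT}) if $j=0$ and from Lemma \ref{CHAIN} if $j\ge1$.

For $|\alpha|\le\delta$ and $\xi=t^\alpha$, the variables (\ref{VARS}) satisfy
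\begin{equation}\label{ZETA}
|\tau_\pm|\le xt^{1-\delta},\qquad\zeta=-|\alpha|-\frac{2|\alpha|}{e^{|\alpha|x'}-1},
\end{equation}
where $x'=x-\alpha^{-1}\log\varpi(\alpha)=x+O(1)$. So Lemma \ref{ZERO}(a) applies when $\delta$ and $t$ are small. Let $\Psi_n$ be the part of $\Psi$ homogeneous of degree $n$ in $(t,\tau_+,\tau_-)$. Then, uniformly in $\alpha$,
\[
\log Q=\Psi_0+\dots+\Psi_j+O(t^{j+\delta}).
\]

\smallskip
\noindent{\it Case $j=0$.} Here $\rho_1\ne\rho_2$. For small real $(\alpha,\zeta)$, the derivative $\partial_\zeta\Psi_0$ is close to $\log(\rho_1/\rho_2)\neq0$. By (\ref{ZETA}),
\[
\Big|\int_{-\delta}^\delta\big(\Psi_0(\alpha,\zeta)-\Psi_0(\alpha,-|\alpha|)\big)d\alpha\Big|\asymp\int_0^\delta\frac{\alpha\,d\alpha}{e^{\alpha x'}-1}\asymp x^{-2}.
\]
This is (\ref{GOAL}) with $k=1$.

\smallskip
\noindent{\it Case $j\ge1$.} For fixed $(\alpha,\xi)$, the variable $\zeta$ is fixed and $\tau_\pm$ are proportional to $t$. So $\Psi_n$ is the term of order $t^n$ in the Taylor expansion of $\log Q$ at fixed $\xi$, which is given by Lemma \ref{CHAIN}.

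The function $d$ of that lemma is holomorphic at $0$ by Lemma \ref{ZERO}(b), and it is odd by (\ref{XPROP}). On the physical curve $\xi X_0=e^{-\alpha x''}$, where $x''=x-\alpha^{-1}\log X_0(\alpha)=x+O(1)$ is even in $\alpha$. Hence $\Psi_n=c_n(\alpha)t^n$ for $n<j$, and
\[
t^{-j}\Psi_j=c_j(\alpha)+d(\alpha)1_{\alpha<0}-\frac{d(|\alpha|)}{e^{|\alpha|x''}-1}.
\]
Evaluating these identities at one fixed $t$ shows that $c_0,\dots,c_j$ are bounded on $0<|\alpha|\le\delta$. We conclude that
\[
\mathcal I(t)=P(t)-2t^j\int_0^\delta\frac{d(\alpha)}{e^{\alpha x''}-1}\,d\alpha+O(t^{j+\delta}).
\]
Since $d\not\equiv0$ on the connected set $\Sigma'$, we have $d(\alpha)\sim d_k\alpha^k$ at $0$, with $d_k\ne0$ and $k\ge1$. By dominated convergence the integral is asymptotic to
\[
d_k\,x^{-k-1}\int_0^\infty\frac{v^k\,dv}{e^v-1}.
\]
This proves (\ref{GOAL}).
\end{proof}

\section{The scattering matrix with flux}\label{SCAT}

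We now translate Proposition \ref{CRUCIAL} into scattering theory. Let $0\le\alpha<1$ and $\lambda>0$. Write $I=\diag I_{|\mu|}(\lambda)$ and $K=\diag K_\mu(\lambda)$, and put
\begin{equation}\label{T}
T(\alpha,\lambda)=IK^{-1}-K^{-1}B^{-1}K^{-1}.
\end{equation}
This operator is of trace class. In trace norm it is continuous in $\alpha$ and real analytic in $\lambda$.

The Wronskian of $K_\mu(\lambda r)$ and $I_{|\mu|}(\lambda r)$ is $1/r$. Using this, one checks that for every finitely supported sequence $f$ the function
\begin{equation}\label{TSOL}
\sum_m\big(f_mI_{|\mu|}(\lambda r)-(Tf)_mK_\mu(\lambda r)\big)e^{i\mu\varphi}
\end{equation}
satisfies $\partial_ru=\Lambda u$ at $r=1$. So it extends to a solution in $E$ vanishing on $\partial\Omega$, and this property characterizes $T$. Define
\begin{equation}\label{S}
S^0(\alpha)=\diag e^{i\pi(\mu-|\mu|)},\qquad S(\alpha,\lambda)=S^0(\alpha)-i\pi\diag(e^{i\pi\mu})\,T(\alpha,\lambda).
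\end{equation}

\begin{prop}\label{TRACES}
Assume condition {\rm(i)} of Theorem \ref{MAIN}. Then
\[
\Tr\big(S(\alpha,\lambda)^q-S^0(\alpha)^q\big)
\]
is the same for $\Omega_1$ and $\Omega_2$, for all $q\ge1$, $0\le\alpha<1$ and $\lambda>0$.
\end{prop}

\begin{proof}
Fix $0<\alpha<1$ and write $\xi=Yt^\alpha$. Then $e_m$ is proportional to $(I_{-\mu}-YI_\mu)(\lambda r)$. Since $I_{-\mu}-I_\mu=\frac2\pi\sin(\pi\mu)K_\mu$, it is also proportional to $(K_\mu+y_mI_{|\mu|})(\lambda r)$, where
\[
y_m=\frac{\pi(1-Y)}{2\sin\pi\mu}\quad(\mu>0),\qquad y_m=\frac{\pi(1-Y)}{2Y\sin\pi\mu}\quad(\mu<0).
\]
With $y=\diag(y_m)$, the Wronskian gives
\[
\Theta-\Theta^{\rm ph}=K^{-1}y(1+yIK^{-1})^{-1}K^{-1}.
\]
By (\ref{T}) and cyclicity of the determinant,
\[
\det\big[(\Lambda-\Theta)B^{-1}\big]=\frac{\det(1+yT)}{\det(1+yIK^{-1})}.
\]
Therefore
\begin{equation}\label{RATIO}
\frac{Q(\alpha,Yt^\alpha,t)}{Q(\alpha,t^\alpha,t)}=\frac{\det(1+yT_1)}{\det(1+yT_2)} .
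\end{equation}

By Proposition \ref{CRUCIAL}, Lemma \ref{CHAIN} applies for every $j$. So for all small $t>0$, $Q$ is independent of $\xi$ on an open set. The right side of (\ref{RATIO}) is meromorphic in $Y\ne0$ and equals $1$ at $Y=1$. Hence $\det(1+yT_1)=\det(1+yT_2)$ for all $Y\neq0$. By analyticity this holds for all $\lambda>0$.

Now take $Y=(1-\sigma e^{2\pi i\alpha})/(1-\sigma)$ with $\sigma$ small. Then
\[
y=i\pi\sigma(1-\sigma S^0)^{-1}\diag(e^{i\pi\mu}),\qquad 1+yT=(1-\sigma S^0)^{-1}(1-\sigma S).
\]
Consequently
\[
\log\det(1+yT)=-\sum_{q\ge1}\frac{\sigma^q}q\Tr\big(S^q-(S^0)^q\big).
\]
Comparing coefficients proves the claim for $\alpha>0$. The case $\alpha=0$ follows by continuity.
\end{proof}

\section{A trace formula at imaginary frequency}\label{TF}

In this section $\Omega$ is smooth, with positive curvature, $0\in\Omega$ and $\overline\Omega\subset\{r<1\}$. Analyticity is not needed. Put
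\[
Z_{p,q}(\lambda)=\int_0^1e^{-2\pi ip\alpha}\Tr\big(S(\alpha,\lambda)^q-S^0(\alpha)^q\big)\,d\alpha .
\]

\begin{theo}\label{TRACE}
For $0<p<q$,
\[
\lim_{\lambda\to+\infty}\lambda^{-1}\log|Z_{p,q}(\lambda)|=\ML_\Omega(p,q).
\]
\end{theo}

Throughout the proof $\lambda$ is large. We use the maximum principle in the following form. If $(\Delta-\lambda^2)v\le0$ on a region of $\tE$, and $v$ is bounded below and non-negative on the boundary, then $v\ge0$. To see this, add a small multiple of $\cosh\eta\varphi+\cosh\eta r$, with $\eta$ small.

\subsection{The scattering kernel on the cover}

For $\theta\in\R$, consider Sommerfeld's plane wave \cite{So} on the universal cover of the punctured plane,
\[
\psi_\theta(r,\varphi)=\int_\R I_{|\mu|}(\lambda r)e^{i\mu\gamma}d\mu,\qquad\gamma=\varphi-\theta .
\]
Schl\"afli's formula
\[
\pi I_\nu(z)=\int_0^\pi e^{z\cos v}\cos\nu v\,dv-\sin\pi\nu\int_0^\infty e^{-z\cosh v-\nu v}dv
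\]
gives, for $|\gamma|\ne\pi$,
\begin{equation}\label{SOMM}
\psi_\theta=e^{\lambda r\cos\gamma}1_{|\gamma|<\pi}-\frac1\pi\int_0^\infty e^{-\lambda r\cosh v}\sum_\pm\frac{\pi\pm\gamma}{v^2+(\pi\pm\gamma)^2}\,dv .
\end{equation}
The last term has modulus at most $e^{-\lambda r}$, and it is $O(\gamma^{-2}K_0(\lambda r))$ for $|\gamma|\ge2\pi$. Also $\psi_\theta\to0$ uniformly as $r\to0$. So a negative infimum of $\psi_\theta$ would be attained, which is impossible since $\Delta\psi_\theta=\lambda^2\psi_\theta$. Thus $\psi_\theta\ge0$.

Let $w_\theta$ be the bounded solution on $\tE$ with boundary values $\psi_\theta$, and put $u_\theta=\psi_\theta-w_\theta$. By the maximum principle,
\begin{equation}\label{UB}
0\le u_\theta\le\psi_\theta\le C(1+\gamma^2)^{-1}e^{\lambda g_\theta},\qquad g_\theta=r\cos\min(|\gamma|,\pi).
\end{equation}
The sum of $w_\theta$ over deck transformations is bounded, again by the maximum principle. So for $r\ge1$ the Fourier transform of $w_\theta$ in $\varphi$ is bounded, and it must be a multiple of $K_\mu(\lambda r)$:
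\[
w_\theta=\int_\R c_\theta(\mu)K_\mu(\lambda r)e^{i\mu\varphi}d\mu,\qquad r>1 .
\]
The ratio $K_\mu/K_0$ decreases to $1$ at infinity. Hence
\[
\mathcal T(\varphi,\theta):=\lim_{r\to\infty}\frac{w_\theta(r,\varphi)}{K_0(\lambda r)}=\int c_\theta(\mu)e^{i\mu\varphi}d\mu .
\]
Green's formula on $\tE\cap\{r<2\}$ gives $2\pi c_\theta(\mu)=\int_{\partial\tE}I_{|\mu|}(\lambda r)e^{-i\mu\varphi}\partial_nu_\theta\,ds$. Therefore
\begin{equation}\label{GREEN}
\mathcal T(\varphi,\theta)=\frac1{2\pi}\int_{\partial\tE}\psi_\varphi\,\partial_nu_\theta\,ds .
\end{equation}

We regard $L^2(\R)$ as the direct integral of the spaces of functions of flux $\alpha$. The families $T$, $S$, $S^0$ then define bounded operators $\mathbf T$, $\mathbf S$, $\mathbf S^0$ on $L^2(\R)$. The superposition $\frac1{2\pi}\int u_\theta e^{i\mu\theta}d\theta$ has the form (\ref{TSOL}), so the kernel of $\mathbf T$ is $\mathcal T/2\pi$. With $D=-i\partial_\theta$, formula (\ref{S}) becomes
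\[
\mathbf S=e^{i\pi D}\big(e^{-i\pi|D|}-i\pi\mathbf T\big).
\]
Away from $\gamma=\pm\pi$, the convolution kernel of $e^{-i\pi|D|}$ is $-i/(\pi^2-\gamma^2)$. Hence for $\theta'-\theta\ne0,2\pi$,
\begin{equation}\label{KERNEL}
\mathbf S(\theta,\theta')=-\tfrac i2A(\theta+\pi,\theta'),\qquad A(\varphi,\theta)=\mathcal T(\varphi,\theta)+\frac2{\pi^2-(\varphi-\theta)^2}.
\end{equation}
By (\ref{SOMM}), in the shadow region $|\varphi-\theta|>\pi$ we have
\begin{equation}\label{FAR}
-A(\varphi,\theta)=\lim_{r\to\infty}u_\theta(r,\varphi)/K_0(\lambda r).
\end{equation}

\subsection{Estimates on the kernel}

Put $G(\varphi,\theta)=H(\varphi-\frac\pi2,\theta+\frac\pi2)$. This function is symmetric. It equals $2h(\frac{\varphi+\theta}2)\cos\frac\gamma2$ for $|\gamma|\le\pi$, and $-\int_{\theta+\pi/2}^{\varphi-\pi/2}h$ for $\gamma\ge\pi$. Constants without the subscript $\epsilon$ will be independent of $\epsilon$.

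\begin{lem}\label{EST}
Fix a small $\epsilon>0$. For all large $\lambda$:
\begin{enumerate}
\item[(a)] $|\partial_\varphi^k\mathcal T|\le C_k\lambda^{k+1}e^{\lambda\max(G,0)}$ for every $k\ge0$;
\item[(b)] $A\ge c_\epsilon e^{\lambda G}$ if $|\gamma|\le\pi-\epsilon$;
\item[(c)] $|A|+|\partial_\varphi A|\le C_\epsilon e^{\lambda(G+C\epsilon|\gamma|)}$ if $|\gamma|\ge\pi+2\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
\noindent{\bf(a)} Combine (\ref{UB}) with elliptic estimates at scale $1/\lambda$. On $\partial\tE$, the functions $\partial_nu_\theta$ and $\partial_\theta^k\psi_\theta$ obey the last bound in (\ref{UB}), with extra factors $\lambda$ and $\lambda^k$ respectively. By (\ref{GREEN}), it remains to check that $g_\theta+g_\varphi\le\max(G,0)$ on $\partial\tE$.

If $|\varphi-\theta|\ge\pi$, the two angles in $g_\theta$ and $g_\varphi$ add up to at least $\pi$, so $g_\theta+g_\varphi\le0$. The same bound holds if one of the two terms is $-r$. In the remaining case the sum is $x\cdot(\omega(\theta)+\omega(\varphi))\le G$.

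\noindent{\bf(b)} Let $|\beta-\theta|<\pi/2$. Consider the half-plane $\{x\cdot\omega(\beta)>h(\beta)\}$, lifted so that its polar angles lie within $\pi/2$ of $\beta$. Let $x^*$ be the mirror image of $x$ in its edge. By (\ref{SOMM}), the solution
\[
u_\theta-e^{\lambda x\cdot\omega(\theta)}+e^{\lambda x^*\cdot\omega(\theta)}
\]
is bounded below in the half-plane. It is non-negative on the edge, hence everywhere, and it vanishes at $z(\beta)$. Thus
\[
\partial_nu_\theta(z(\beta))\ge2\lambda\cos(\beta-\theta)\,e^{\lambda z(\beta)\cdot\omega(\theta)} .
\]
The integrand of (\ref{GREEN}) is non-negative. Keep only the arc $|\beta-\frac{\varphi+\theta}2|\le1/\lambda$, on which $\psi_\varphi\ge\frac12e^{\lambda z(\beta)\cdot\omega(\varphi)}$ by (\ref{SOMM}). This gives $A\ge\mathcal T\ge c_\epsilon e^{\lambda G}$.

\noindent{\bf(c)} By reflection we may take $\gamma>0$. We first bound $A$ for $\gamma\ge\pi+\epsilon$. Write points of $\tE$ as $z(\beta)+n\omega(\beta)$, and put
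\[
\beta_1=\theta+\pi/2,\qquad\beta_2=\varphi-\pi/2-\epsilon\ge\beta_1 .
\]
On the region $\beta\ge\beta_1$ the function $g_\theta$ is bounded above, so $u_\theta$ is bounded. On the ray $\beta=\beta_1$ we have $g_\theta=-h'(\beta_1)$.

In the coordinates (\ref{METRIC}),
\[
\Delta e^{-ks}=(k^2J^{-2}+kJ_sJ^{-3})e^{-ks},\qquad|J_s|J^{-3}\le|\kappa'|/\kappa\le2C_0 .
\]
So $e^{-(\lambda-C_0)s}$ is a supersolution. By the maximum principle, on the ray $\beta=\beta_2$ we have
\[
u_\theta\le M:=C\exp\big(-\lambda h'(\beta_1)-(\lambda-C_0)(s(\beta_2)-s(\beta_1))\big).
\]

Let $\psi^o$ be the Sommerfeld wave with direction $\beta_2-\pi/2$, formed with the point $o=z(\beta_2)-\epsilon\omega(\beta_2)\in\Omega$ as origin. On the ray $\beta=\beta_2$ it is at least $1-e^{-\lambda\epsilon}\ge\frac12$. Hence $u_\theta\le2M\psi^o$ on $\beta\ge\beta_2$. Passing to the limit in (\ref{FAR}) gives
\[
0\le-A\le C_\epsilon Me^{\lambda o\cdot\omega(\varphi)} .
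\]
Now $o\cdot\omega(\varphi)=h'(\beta_2)+O(\epsilon)$, and
\[
s(\beta_2)-s(\beta_1)=h'(\beta_2)-h'(\beta_1)+\int_{\beta_1}^{\beta_2}h .
\]
It follows that $|A|\le M':=C_\epsilon e^{\lambda(G+C\epsilon)+C|\gamma|}$.

In this region $\partial_\varphi^kA=O(\lambda^{k+1})$ by (a). Interpolation on an interval of length $\epsilon$ gives
\[
|\partial_\varphi A|\le C_{k,\epsilon}\big(M'+\lambda^2M'^{\,1-1/k}\big).
\]
Since $|G|\le|\gamma|$, the choice $k\ge1/\epsilon$ proves (c).
\end{proof}

\subsection{Proof of Theorem \ref{TRACE}}

By the direct integral decomposition, $Z_{p,q}$ is the trace of
\[
1_{[0,2\pi]}\big(\mathbf S^q-(\mathbf S^0)^q\big)1_{[2\pi p,\,2\pi p+2\pi]},
\]
where the two intervals are identified by translation. Partition $\R$ into intervals of length $\epsilon=2\pi/N$, and insert this partition between the factors. We obtain a sum over chains $(\Delta_0,\dots,\Delta_q)$ of intervals, with $\Delta_0\subset[0,2\pi]$ and $\Delta_q=\Delta_0+2\pi p$, of products of the blocks $1_{\Delta_{k-1}}\mathbf S1_{\Delta_k}$.

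Let $\theta_k$ be the centre of $\Delta_k$, and put $\vartheta_k=\theta_k+\pi/2$. Then $G(\theta_{k-1}+\pi,\theta_k)=H(\vartheta_{k-1},\vartheta_k)$. Call a block \emph{grazing} if its step $\vartheta_k-\vartheta_{k-1}$ lies within $4\epsilon$ of $\{0,2\pi\}$. Call it \emph{reflecting} if it is not grazing and its step lies in $(0,2\pi)$.

The inclusion $H^1\subset L^2$ on an interval is Hilbert--Schmidt. So the trace norm of a block is controlled by the supremum of its kernel and of one derivative. By (\ref{KERNEL}) and Lemma \ref{EST}(a) and (c), a non-grazing block has trace norm at most
\begin{equation}\label{BLOCK}
C_\epsilon\exp\lambda\big(H(\vartheta_{k-1},\vartheta_k)+C\epsilon(1+|\vartheta_k-\vartheta_{k-1}|)\big).
\end{equation}
On a grazing block $H=O(\epsilon)$. By (a), such a block is a block of the unitary operator $\mathbf S^0$ plus an operator of trace norm at most $C_\epsilon e^{C\epsilon\lambda}$. In particular it obeys (\ref{BLOCK}) in operator norm. There are three kinds of chains.

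\smallskip
\noindent{\it All blocks reflecting.} These chains contribute
\[
(-i/2)^q\int\prod_{k=1}^qA(\theta_{k-1}+\pi,\theta_k)\,d\theta_0\cdots d\theta_{q-1},
\]
integrated over a bounded region. The integrand is positive. For small $\epsilon$ the region contains a maximizer of the action, by Proposition \ref{ACTION}. By Lemma \ref{EST}(a) and (b), the modulus of this contribution is $\exp(\lambda\ML_\Omega(p,q)+o(\lambda))$.

\smallskip
\noindent{\it Some block non-reflecting and some block non-grazing.} Such a product is of trace class. The configuration $(\vartheta_k)$ lies within $O(\epsilon)$ of a non-reflecting one, so its action is at most $\mathcal L'+C\epsilon$. By (\ref{COERC}), its action is also at most $C-c\sum|\vartheta_k-\vartheta_{k-1}|$. For small $\epsilon$, (\ref{BLOCK}) then shows that these chains are summable in trace norm, with sum at most $C_\epsilon e^{\lambda(\mathcal L'+C\epsilon)}$.

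\smallskip
\noindent{\it All blocks grazing.} There are finitely many such chains. Each product differs from the corresponding product for $\mathbf S^0$ by at most $C_\epsilon e^{C\epsilon\lambda}$ in trace norm. What remains consists of these products for $\mathbf S^0$, minus the diagonal blocks of $(\mathbf S^0)^q$. It does not depend on $\lambda$, and it is of trace class because the total and all the other terms are.

\smallskip
Since $0\le\mathcal L'<\ML_\Omega(p,q)$, the first kind dominates when $\epsilon$ is small. This proves Theorem \ref{TRACE}.\qed

\section{Completion of the proofs of the main results}

\subsection{Proof of Theorem \ref{MAIN}}

The implication (ii)$\Rightarrow$(i) is clear from (\ref{HEAT}). The implication (iii)$\Rightarrow$(ii) follows from the theorem of Eckmann and Pillet quoted in the introduction.

Assume (i). The normalization of \S\ref{FLUX} affects none of the three conditions. Take $\alpha=0$, so that $S^0=1$, and continue analytically through $\Re\lambda>0$ to $\lambda=-ik$. By the unique solvability of the outgoing exterior Dirichlet problem, $T(0,\lambda)$ continues in trace norm to every such point with $k>0$. We have
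\[
I_m(-ikr)=\tfrac12i^{-m}\big(H_m^{(1)}+H_m^{(2)}\big)(kr),\qquad K_m(-ikr)=\tfrac\pi2i^{m+1}H^{(1)}_m(kr).
\]
So (\ref{TSOL}) becomes
\[
\tfrac12\sum_mi^{-m}\Big(f_mH_m^{(2)}(kr)+\big(S(0,-ik)f\big)_mH^{(1)}_m(kr)\Big)e^{im\varphi}.
\]
Thus $S(0,-ik)$ is unitarily equivalent to $S_\Omega(k)$.

By Proposition \ref{TRACES}, the traces $\Tr(S_\Omega(k)^q-1)$ agree for the two domains, for all $q$. Hence so do the traces of all powers of $S_\Omega(k)-1$, and so do the entire functions $\det(1+\sigma(S_\Omega(k)-1))$. Their zeros give (iii).\qed

\subsection{Proof of Theorem \ref{MLS}}

By Proposition \ref{TRACES}, the two domains have the same functions $Z_{p,q}$. Apply Theorem \ref{TRACE}.\qed

\subsection{Proof of Theorem \ref{COEF}}

By Proposition \ref{CRUCIAL} the two domains have the same $X$, and $X_0$ determines $\rho$. We claim that for $0<\alpha<1$,
\begin{equation}\label{X1}
\frac{X_1(\alpha)}{X_0(\alpha)}=2\alpha\Big(\frac{\rho^2}{\alpha^2-1}-\sum_{n\ge1}\frac{n|b_n|^2}{\alpha^2-n^2}\Big).
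\end{equation}
The right side is meromorphic in $\C$. Its residue is $\rho^2-|b_1|^2$ at $\alpha=1$, and $-n|b_n|^2$ at $\alpha=n\ge2$. So (\ref{X1}) implies the theorem.

At $\xi=1/X(\alpha,t)$, the kernel of $\Lambda-\Theta$ is spanned by a vector holomorphic in $t$. It defines a solution $u=u_0+tu_1+\cdots$ of $\partial_z\partial_{\bar z}u=tu$ in $E$, vanishing on $\partial\Omega$. In $r\ge1$, the $m$th mode of $u$ is a multiple of $e_m$. By the proof of Lemma \ref{HARM} we may take $u_0=w^\alpha-\bar w^{-\alpha}$.

Since $b_0=0$, the modes $m=\pm1$ of $u_0$ vanish. Hence, modulo $t^2$, the solution $u$ is a combination of the functions
\begin{align*}
U_\mu e^{i\mu\varphi}&\equiv z^\mu+t\bar z\,\frac{z^{\mu+1}}{\mu+1}&&(m\le0),\\
U_{-\mu}e^{i\mu\varphi}&\equiv\bar z^{-\mu}+tz\,\frac{\bar z^{1-\mu}}{1-\mu}&&(m\ge0).
\end{align*}
Write (\ref{RIEM}) as $z=\sum_{l\le1}z_lw^l$. The primitives of flux $\alpha$ of $w^\alpha dz$ and $\bar w^{-\alpha}d\bar z$ are
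\[
P_+=\sum_l\frac{lz_l}{l+\alpha}w^{l+\alpha},\qquad P_-=\sum_l\frac{l\bar z_l}{l-\alpha}\bar w^{l-\alpha}.
\]
It follows that $v=u_1-\bar zP_++zP_-$ is harmonic in $E$ and has the form (\ref{FORM}).

Let $Aw^\alpha-B\bar w^{-\alpha}$ be the zeroth mode of $v$ in the coordinate $w$. The zeroth mode of $u$ in $r\ge1$ is then
\[
\rho^{-\alpha}(1+tA)U_\alpha-\rho^\alpha(1+tB)U_{-\alpha}+O(t^2).
\]
Comparison with (\ref{EM}) gives $X_1/X_0=B-A$. Finally, $u_1=0$ on $|w|=1$. The coefficient of $e^{i\alpha\arg w}$ in this equation reads
\[
A-B+\sum_ll|z_l|^2\Big(\frac1{l+\alpha}-\frac1{l-\alpha}\Big)=0 .
\]
This is (\ref{X1}).\qed

\subsection{Proof of Corollary \ref{COR}}

Zhou \cite[Theorem 1]{Zh} proved that if two smooth convex plane domains of positive curvature are Dirichlet isospectral and one is analytic, then so is the other. This gives (a); it is the only place where that result is used.

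Ellipses are characterized by $b_n=0$ for $n\ge2$, and their semi-axes are $\rho\pm|b_1|$. So (b) follows from Theorem \ref{COEF}.

In (c), each $b_n$ is real by symmetry, and it varies continuously by the Carath\'eodory kernel theorem. By Theorem \ref{COEF}, $\rho$ and $|b_n|$ are constant for $n\ge1$. Hence $b_n$ is constant for $n\ge1$, and only $b_0$ can vary.\qed

\begin{thebibliography}{DKW}

\bibitem[BB]{BB} R. Balian and C. Bloch, Distribution of eigenfrequencies for the wave equation in a finite domain I, III, Ann. Physics 60 (1970), 401--447; 69 (1972), 76--160.

\bibitem[BLR]{BLR} C. Bardos, G. Lebeau and J. Rauch, Scattering frequencies and Gevrey 3 singularities, Invent. Math. 90 (1987), 77--114.

\bibitem[BH]{BH} M. V. Berry and C. J. Howls, High orders of the Weyl expansion for quantum billiards: resurgence of periodic orbits, and the Stokes phenomenon, Proc. Roy. Soc. London A 447 (1994), 527--555.

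\bibitem[BM]{BM} M. Bialy and A. E. Mironov, Angular billiard and algebraic Birkhoff conjecture, Adv. Math. 313 (2017), 102--126.

\bibitem[BK]{BK} L. Buhovsky and V. Kaloshin, Non-isometric domains with the same Marvizi--Melrose invariants, arXiv:1801.00952.

\bibitem[DKW]{DKW} J. De Simoi, V. Kaloshin and Q. Wei, Dynamical spectral rigidity among $\Z_2$-symmetric strictly convex domains close to a circle, Ann. of Math. 186 (2017), 277--314.

\bibitem[DS]{DS} E. Doron and U. Smilansky, Semiclassical quantization of chaotic billiards: a scattering theory approach, Nonlinearity 5 (1992), 1055--1084.

\bibitem[EP]{EP} J.-P. Eckmann and C.-A. Pillet, Spectral duality for planar billiards, Comm. Math. Phys. 170 (1995), 283--313.

\bibitem[ERT]{ERT} G. Eskin, J. Ralston and E. Trubowitz, On isospectral periodic potentials in $\R^n$, Comm. Pure Appl. Math. 37 (1984), 647--676.

\bibitem[HZ]{HZ} H. Hezari and S. Zelditch, One can hear the shape of ellipses of small eccentricity, Ann. of Math. 196 (2022), 1083--1134.

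\bibitem[K]{K} M. Kac, Can one hear the shape of a drum?, Amer. Math. Monthly 73 (1966), no. 4, part II, 1--23.

\bibitem[KV]{KV} I. Koval and A. Vig, Silent orbits and cancellations in the wave trace, arXiv:2408.09238.

\bibitem[MM]{MM} S. Marvizi and R. Melrose, Spectral invariants of convex planar regions, J. Differential Geom. 17 (1982), 475--502.

\bibitem[OPS]{OPS} B. Osgood, R. Phillips and P. Sarnak, Moduli space, heights and isospectral sets of plane domains, Ann. of Math. 129 (1989), 293--362.

\bibitem[PS]{PS} V. Petkov and L. Stoyanov, {\it Geometry of Reflecting Rays and Inverse Spectral Problems}, Wiley, 1992.

\bibitem[SZ]{SZ} J. Sj\"ostrand and M. Zworski, The complex scaling method for scattering by strictly convex obstacles, Ark. Mat. 33 (1995), 135--172.

\bibitem[So]{So} A. Sommerfeld, Mathematische Theorie der Diffraction, Math. Ann. 47 (1896), 317--374.

\bibitem[V]{V} A. Voros, The return of the quartic oscillator. The complex WKB method, Ann. Inst. H. Poincar\'e A 39 (1983), 211--338.

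\bibitem[Z1]{Z1} S. Zelditch, Inverse spectral problem for analytic domains I: Balian--Bloch trace formula, Comm. Math. Phys. 248 (2004), 357--407; arXiv:math/0111077.

\bibitem[Z2]{Z2} S. Zelditch, Inverse spectral problem for analytic domains II: $\Z_2$-symmetric domains, Ann. of Math. 170 (2009), 205--269.

\bibitem[Zh]{Zh} J. Zhou, Boundary analyticity and the Dirichlet spectrum of strictly convex plane domains, arXiv:2612.42616.

\end{thebibliography}

\end{document}
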